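\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\title{Cyclic decompositions of complete graphs\\ into graphs of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
A graph with $m$ edges has a $\rho$-labelling when it can be placed in $\Z_{2m+1}$ so that
its translates decompose $K_{2m+1}$. All large trees are known to have one, and the same has been
conjectured for $2$-regular graphs and for bipartite graphs. We prove that, for each $\Delta$, every
sufficiently large graph of maximum degree at most $\Delta$ without isolated vertices or isolated
edges has a $\rho$-labelling. Thus the statement of the Ringel--Kotzig conjecture holds for all these
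graphs, and the conjecture on $2$-regular graphs has at most finitely many exceptions. We also
determine which of these graphs generate a cyclic decomposition of the cocktail party graph of order
$2m+2$, and which generate a $1$-rotational decomposition of $K_{2m}$.
\end{abstract}

\section{Introduction}

Given finite simple graphs $H$ and $\Gamma$, an {\it $H$-decomposition} of $\Gamma$ is a set of copies
of $H$ in $\Gamma$, called {\it blocks}, such that each edge of $\Gamma$ lies in exactly one of them.
It is {\it cyclic} if it is invariant under a cyclic group acting sharply transitively on the vertices,
and {\it $1$-rotational} if it is invariant under a cyclic group which fixes one vertex and is sharply
transitive on the rest. We add the word {\it purely} when the group is also sharply transitive on the
blocks. Throughout, $m$ is the number of edges of $H$.

Ringel \cite{Ri} conjectured in 1963 that $K_{2m+1}$ has an $H$-decomposition whenever $H$ is a tree,
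and Kotzig conjectured that it can be taken cyclic. Rosa \cite{Ro} introduced {\it $\rho$-labellings}
and showed that a graph has one precisely when it gives a purely cyclic decomposition of $K_{2m+1}$.
Ringel's conjecture was proved for large trees of bounded degree by Joos, Kim, K\"uhn and Osthus
\cite{JKKO}. For all large trees it was proved by Montgomery, Pokrovskiy and Sudakov \cite{MPS}, who
obtained Kotzig's form, and independently by Keevash and Staden \cite{KS}.

Much less is known for other graphs. El-Zanati and Vanden Eynden conjectured that every $2$-regular
graph and every bipartite graph has a $\rho$-labelling; see the surveys \cite{EV,Ga}. The results
recorded there concern particular families, such as the disjoint unions of triangles treated by Dinitz
and Rodney \cite{DR}. Some restriction on $H$ is unavoidable. For $H=K_k$ an $H$-decomposition of
$K_{2m+1}$ is a projective plane of order $k-1$, and the Bruck--Ryser theorem excludes infinitely many $k$.

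The general results closest to ours are of three kinds. Wilson's theorem \cite{W} decomposes $K_v$
into any fixed graph, but only for $v$ large in terms of that graph. Allen, B\"ottcher, Clemens and Taraz
\cite{ABCT} extended Ringel's statement, without the group, to graphs of bounded degeneracy with
linearly many leaves and a mild bound on the maximum degree. For arbitrary graphs of bounded degree,
Kim, K\"uhn, Osthus and Tyomkyn \cite{KKOT} found packings which miss an arbitrarily small proportion of
the edges, and Ehard, Glock and Joos \cite{EGJ} found cyclic packings of this kind. As far as we know, an
exact decomposition of $K_{2m+1}$ was not known for all large cubic graphs, even with no symmetry required.

Our main result is the following, where $K_{2m+2}-I$ is the complete graph minus a $1$-factor.

\begin{thm}\label{main}
For each $\Delta$ there is an $m_0$ with the following property. Let $H$ be a graph with $m\ge m_0$
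edges and maximum degree at most $\Delta$, each of whose components has at least three vertices. Then:
\begin{itemize}
\item[$(i)$] $K_{2m+1}$ has a purely cyclic $H$-decomposition;
\item[$(ii)$] $K_{2m+2}-I$ has a purely cyclic $H$-decomposition if and only if $H$ has a vertex of odd
degree or $m\equiv0,3\pmod 4$;
\item[$(iii)$] $K_{2m}$ has a purely $1$-rotational $H$-decomposition if and only if $H$ has a vertex
of degree $1$.
\end{itemize}
\end{thm}

Applying $(i)$ to disjoint unions of copies of $H$ gives the next statement.

\begin{cor}\label{cor}
For $H$ as in Theorem \ref{main}, $K_v$ has a cyclic $H$-decomposition for every $v>1$ with
$v\equiv1\pmod{2m}$.
\end{cor}

As in the work of Buratti, Rinaldi and Traetta \cite{BRT} on $3$-pyramidal Steiner triple
systems, the design is replaced by a difference family, and the obstruction is found by counting the
differences outside a subgroup of index $2$. The family is then built in pieces, one of which takes the
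differences that the others leave. For this piece we use a system of stars whose centres can slide.

Several ideas in the construction are borrowed. The overall scheme is Montgomery's distributive
absorption \cite{Mo}, which was applied to $\rho$-labellings of trees in \cite{MPS}. Building a gadget with
many states from gadgets with two states follows M\"uyesser and Pokrovskiy \cite{MP}, and labelling one
independent set at a time by a hypergraph matching follows \cite{EGJ}. The ingredient which frees us from
any assumption on the local structure of $H$ is the switch of Lemma \ref{switch}.

Section 2 gives the translation into differences. Section 3 proves the ``only if'' part of
Theorem \ref{main}, and Section 4 proves the ``if'' part, including $(i)$.

\section{Difference families and cyclic decompositions}

A {\it colour} of $\Z_n$ is a pair $[c]=\{c,-c\}$ with $2c\neq0$. For a set $S$ of colours we write
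$c\in S$ when $[c]\in S$, and we let $\Gamma(S)$ be the graph on $\Z_n$ in which $x$ and $y$ are
adjacent when $x-y\in S$. If $S$ consists of all colours, then $\Gamma(S)$ is $K_n$ for odd $n$ and
$K_n-I$ for even $n$. A {\it class} is a coset of $2\Z_n$, and $c$ and $-c$ always lie in the same class.
For even $n$ we may therefore speak of even and odd colours.

An {\it $S$-labelling} of a graph $H$ with $|S|$ edges is an injection $f:V(H)\to\Z_n$ such that the
colours $[f(u)-f(v)]$ of the edges $uv$ of $H$ are exactly the members of $S$. In other words, $f(H)$ is
the only base block of a difference family covering $S$. A $\rho$-labelling is the case in which $n$ is odd
and $S$ consists of all colours. The next lemma is standard.

\begin{lem}\label{DF}
The graph $\Gamma(S)$ has an $H$-decomposition on whose blocks $\Z_n$ is sharply transitive if and only if
$H$ has an $S$-labelling. For odd $n$, the graph $K_{n+1}$ has a purely $1$-rotational $H$-decomposition
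if and only if $H$ has a vertex $w$ of degree $1$ such that $H-w$ has a $\rho$-labelling in $\Z_n$.
\end{lem}
\begin{proof}
The edges of one colour form an orbit of length $n$, and so do the edges through a fixed vertex $\infty$.
The $n$ translates of a subgraph cover each edge of such an orbit as many times as the subgraph meets
the orbit. So they form a decomposition exactly when the subgraph meets each orbit once.
\end{proof}

\begin{ex}
The cycles $(0,1,3)$ and $(6,10,5,12)$ are disjoint and carry the colours $[1],\dots,[7]$, both in
$\Z_{15}$ and in $\Z_{16}$. So $C_3\cup C_4$ gives purely cyclic decompositions of $K_{15}$ and of $K_{16}-I$.
\end{ex}

The following example contains the main device of Section 4.

\begin{ex}
For large $n$, the triangles $\{7,6,0\}$, $\{35,32,20\}$, $\{40,49,57\}$ carry the colours
$$1,7,6;\qquad 3,15,12;\qquad 9,17,8.$$
After adding $2$ to the first vertex of each triangle, they carry
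$$3,9,6;\qquad 5,17,12;\qquad 7,15,8.$$
The net effect is that the single colour $[1]$ has been exchanged for $[5]$.
\end{ex}

\section{The ``only if'' part}

The obstruction in even order is the analogue of Rosa's parity condition for graceful graphs \cite{Ro}.

\begin{lem}\label{cut}
Let $n$ be even and let all degrees of $H$ be even. For any map $f:V(H)\to\Z_n$, the number of edges $uv$
with $f(u)-f(v)$ odd is even.
\end{lem}
\begin{proof}
These edges form a cut. Its size has the parity of the sum of the degrees on one side.
\end{proof}

\begin{thm}\label{non-existence}
If all degrees of $H$ are even and $m\equiv1,2\pmod4$, then $K_{2m+2}-I$ has no purely cyclic
$H$-decomposition. If $H$ has no vertex of degree $1$, then $K_{2m}$ has no purely $1$-rotational
$H$-decomposition.
\end{thm}
\begin{proof}
The only $1$-factor invariant under $\Z_{2m+2}$ is the one given by the involution. The number of odd
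colours of $\Z_{2m+2}$ is $\lceil m/2\rceil$, which is odd for $m\equiv1,2\pmod4$. So the first assertion
follows from Lemmas \ref{DF} and \ref{cut}. The second is contained in Lemma \ref{DF}.
\end{proof}

\section{The ``if'' part}

We prove a more general statement, which shows that Lemma \ref{cut} gives the only obstruction in any
sufficiently dense circulant graph $\Gamma(S)$.

\begin{thm}\label{existence}
For all $\Delta\ge1$ and $\varepsilon>0$ there are $\delta>0$ and $n_0$ with the following property.
Let $n\ge n_0$ and let $S$ be a set of $m\ge(\frac12-\delta)n$ colours of $\Z_n$. Let $H$ be a graph
with $m$ edges, at most $(1-\varepsilon)n$ vertices and maximum degree at most $\Delta$. If $n$ is even,
assume that $H$ has a vertex of odd degree or that $S$ has an even number of odd colours.
Then $H$ has an $S$-labelling.
\end{thm}

We need two known results. The first is the theorem of Pippenger and Spencer, in the form given by Kahn.

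\begin{thm}[\cite{PS,Ka}]\label{nibble}
For all $k$ and $\eta>0$ there is a $\zeta>0$ with the following property. If the edges of a hypergraph
have size at most $k$, each vertex is in at most $D$ edges, and each pair of vertices is in at most
$\zeta D$ edges, then the edges can be partitioned into at most $(1+\eta)D$ matchings.
\end{thm}

\begin{thm}[{\cite[Lemma 10.7]{Mo}}]\label{template}
For every large $h$ there is a bipartite graph of maximum degree at most $100$, with sides $X$ and
$Y\cup Z$, where $|X|=3h$ and $|Y|=|Z|=2h$, which has a perfect matching between $X$ and $Y\cup Z'$ for
every $h$-subset $Z'$ of $Z$.
\end{thm}

\subsection*{The setting}

Suppose that Theorem \ref{existence} fails for some $\Delta$ and $\varepsilon$. Then there is a sequence
of counterexamples with $n\to\infty$ and $m=n/2-o(n)$, and we shall label all its late terms. Passing to a
subsequence, assume that the number $s\in\{1,2\}$ of classes is constant. Constants implied by $O(\cdot)$
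depend only on $\Delta$. Fix positive constants $q,p,\tau$, in this order, each sufficiently small in terms of
$\Delta$, $\varepsilon$ and the preceding ones. Put $h=\lfloor pn\rfloor$ and $K=2\Delta+102$.

If $n$ is even and $H$ has a vertex of odd degree, fix one such vertex $w_0$. Some degree $d\ge1$ is shared
by at least $2m/\Delta^2$ vertices. Among them we greedily choose $\Omega(n)$ {\it sites}, at distance at
least $7$ from each other and from $w_0$. We use different sites for three purposes.
\begin{itemize}
\item At $\kappa h$ sites, where $\kappa=6(1+198\Delta^2)$, we take the site and its $d$ neighbours. We call
this a {\it star}, the site its {\it centre}, and the edges at the centre its {\it spokes}. The neighbours
may be adjacent to one another.
\item At $\lfloor qn\rfloor$ sites we take one incident edge, called a {\it spare edge}.
\item At $\lfloor\tau n\rfloor$ sites we take one incident edge, called a {\it closing edge}.
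\end{itemize}
Let $P$ be the set of vertices of the stars and spare edges. Let $Q$ consist of the ends of the closing edges,
together with $w_0$ if it is defined. Let $e_P$ count the edges inside $P$, and $e_Q$ the edges meeting $Q$.

Call two distinct vertices {\it close} if their distance is at most $3$. Partition the vertices outside
$P\cup Q$ into $r=O(1)$ {\it layers} $V_1,\dots,V_r$, none containing a close pair, so that all vertices of
$V_i$ have the same number $d_i$ of neighbours in $P\cup V_1\cup\dots\cup V_{i-1}$. To do so, colour the
graph of close pairs greedily and then split each colour class according to this number. We have
$$m=e_P+e_Q+\sum_i d_i|V_i|.$$
Passing to a subsequence again, assume that $r$ and the $d_i$ are constant and that each $|V_i|/n$ converges.

We partition $S$ into parts $F,R,C_1,\dots,C_r$, and $\Z_n$ into parts $L',L'',L_1,\dots,L_r$, with
$$|F|=sh+e_Q,\quad |R|=e_P-sh,\quad |C_i|=d_i|V_i|,\quad |L_i|=|V_i|,\quad |L'|,|L''|\ge\varepsilon n/3.$$
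Put $\mu(B)=2|B|/n$ for a part $B$ of $S$, and $\mu(B)=|B|/n$ for a part $B$ of $\Z_n$. Then
$\mu(F)\ge p$ and $\mu(R)\ge q$.

\begin{lem}\label{random}
The partitions can be chosen with the following property. Let $k,l\le K$. Let $\phi_1,\dots,\phi_k$ be
distinct polynomials of the form $x+a$ or $2x+a$, and let $b_1,\dots,b_l$ be distinct elements of $\Z_n$.
Let $B_1,\dots,B_k$ be parts of $S$, let $B'_1,\dots,B'_l$ be parts of $\Z_n$ (repetitions are allowed),
and let $A$ be a class. Then the number of $x\in A$ such that the $[\phi_i(x)]$ are distinct,
$\phi_i(x)\in B_i$ for all $i$, and $x+b_j\in B'_j$ for all $j$, is
$$|A|\prod_i\mu(B_i)\prod_j\mu(B'_j)+o(n),$$
uniformly in all these choices.
\end{lem}
\begin{proof}
Take the two partitions independently and uniformly at random, by cutting random orderings into intervals.
An equation $\phi_i(x)=\pm\phi_j(x)$ with $i\ne j$ has at most four solutions. So for all but $o(n)$ values
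of $x$ the $[\phi_i(x)]$ are distinct members of $S$, and the expected count is as stated. A transposition in
either ordering changes the count by $O(1)$. By the bounded differences inequality for random permutations
\cite{Mc}, a deviation of $n^{2/3}$ has probability $\exp(-\Omega(n^{1/3}))$. There are only polynomially many
choices to consider.
\end{proof}

In particular, $F$ has $h+e_Q/s+o(n)$ colours in each class. Since $e_Q=O(\tau n)$, this number lies
between $h$ and $2h$.

A colour or label is {\it fresh} if it has not yet been chosen for any purpose. In an application of Lemma
\ref{random}, each earlier choice rules out $O(1)$ values of $x$. We can therefore insist on fresh colours and
labels whenever the number of earlier choices in the relevant parts is small compared with the count in the lemma.

\subsection*{The stars and the spare edges}

While labelling the stars we choose only $O(pn)$ colours from $R$ and labels from $L'$. The counts given by
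Lemma \ref{random} are at least $\min\{q,\varepsilon/3\}^Kn/3$. As $p$ is small, freshness can always be required.

Suppose we are given distinct {\it offsets} $o_1,\dots,o_d$ and distinct {\it shifts} $t_1,\dots,t_k$ in
$\Z_n$, where $k\le100$ and $o_l+t_j\ne0$ for all $l,j$. To {\it mount} a star with these data, choose $x$
so that the $d+k$ distinct elements $x-o_l$ and $x+t_j$ are fresh labels in $L'$. Give the labels $x-o_l$ to
the neighbours, and reserve the labels $x+t_j$ for the centre. If the centre is eventually placed at $x+t_j$,
the spokes get the colours $[o_l+t_j]$. The {\it rim colours} $[o_l-o_{l'}]$, $l<l'$, do not depend on $j$.
We always choose them as distinct fresh colours of $R$, whether or not the two neighbours are adjacent.

A {\it gadget} is a set of mounted stars together with a set of colours of $R$, its {\it own} colours.
It {\it absorbs} a set $T$ of further colours if its centres can be placed so that the spokes carry exactly the
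own colours and the colours of $T$, once each. In the next three lemmas, the given colours lie in $F$ or have
already been chosen from $R$.

\begin{lem}\label{switch}
Let $[c]$, $[c+t]$, $[c+2t]$ be distinct colours, with $c+t\in R$. There is a gadget with $d+1$ stars which
absorbs each of $[c]$ and $[c+2t]$, and whose own colours are $[c+t]$ and some fresh colours.
\end{lem}
\begin{proof}
Number the stars $0,\dots,d$. All have shifts $0$ and $t$, and star $i$ has offsets $o_{ij}$ for $j\ne i$.
Put $o_{01}=c$ and $o_{10}=c+t$, and attach the three given colours to the pair $\{0,1\}$. For every other
pair $\{i,j\}$ in turn, put
$$o_{ij}=z,\qquad o_{ji}=-t-z,$$
and attach $[z]$ and $[z+t]$ to this pair. Thus both $[o_{ij}]$ and $[o_{ij}+t]$ are always attached to $\{i,j\}$.
We choose $z$ so that
$$[z],\qquad [z+t],\qquad [z-o_{ik}],\qquad [z+t+o_{jl}]$$
are distinct fresh colours of $R$, where $o_{ik}$ and $o_{jl}$ run over the offsets already defined at stars
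$i$ and $j$. The colours of the last two kinds are the new rim colours.

To apply Lemma \ref{random} we check that the constants $0$, $t$, $-o_{ik}$, $t+o_{jl}$ are distinct.
We have $t\ne0$, and every earlier offset $o$ satisfies $o\ne0$ and $o+t\ne0$. Offsets at the same star are
distinct. Finally, $-o_{ik}=t+o_{jl}$ would give $[o_{ik}]=[o_{jl}+t]$, although these colours are attached
to different pairs. So $z$ can be chosen, and at the end we mount the stars.

Place all centres at shift $0$, or all at shift $t$. In both cases the two spokes belonging to a pair other
than $\{0,1\}$ carry $[z]$ and $[z+t]$. The two spokes belonging to $\{0,1\}$ carry $[c],[c+t]$ in the first
case and $[c+t],[c+2t]$ in the second.
\end{proof}

\begin{lem}\label{link}
For any two distinct colours $[c]$, $[c']$ in the same class there is a gadget with $2(d+1)$ stars and fresh
own colours which absorbs each of them.
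\end{lem}
\begin{proof}
Write $c'=c+2t$, so that $t\ne0$. Choose $y$ so that $[c+y]$, $[c+2y]$, $[c+t+y]$ are distinct fresh colours of $R$.
Apply Lemma \ref{switch} to the progressions $c,\,c+y,\,c+2y$ and $c+2y,\,c+t+y,\,c'$. Unite the two gadgets
and add $[c+2y]$ to the own colours. One of the two gadgets absorbs $[c+2y]$, and the other absorbs $[c]$ or $[c']$,
as required.
\end{proof}

\begin{lem}\label{selector}
For any $k$ distinct colours $[c_1],\dots,[c_k]$ in the same class, $1\le k\le100$, there is a gadget with
$1+2(k-1)(d^2-1)$ stars and fresh own colours which absorbs each one of them.
\end{lem}
\begin{proof}
Take a star with shifts $c_1,\dots,c_k$ and first offset $o_1=0$. For $l=2,\dots,d$ in turn, choose $o_l$ so
that the colours $[o_l+c_j]$, $1\le j\le k$, and $[o_l-o_{l'}]$, $l'<l$, are distinct fresh colours of $R$.
Lemma \ref{random} applies because $o_{l'}+c_j\ne0$. Mount the star.

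For each $l\ge2$ the colours $y_{lj}=[o_l+c_j]$ lie in one class. Make them own colours, and for each $j<k$
add a gadget from Lemma \ref{link} for the pair $y_{lj},y_{l,j+1}$. To absorb $[c_i]$, place the centre of
the first star at shift $c_i$, so that its spokes carry $[c_i]$ and $y_{2i},\dots,y_{di}$. The gadget for
$y_{lj},y_{l,j+1}$ absorbs $y_{lj}$ if $j<i$, and $y_{l,j+1}$ if $j\ge i$. Every $y_{lj}$ is then used once.
\end{proof}

\begin{lem}\label{absorber}
We can label $P$, apart from the centres, from $L'$ and reserve labels of $L'$ for the centres, so that the
following holds. For every $F'\subseteq F$ with exactly $h$ colours in each class, the centres can be placed
so that the edges inside $P$ carry each colour of $R\cup F'$ exactly once. Moreover, each element of $\Z_n$
is the difference of $O(1)$ close pairs of labelled vertices.
\end{lem}
\begin{proof}
For each class take a copy of the graph in Theorem \ref{template}. Identify the colours of $F$ in that class
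with some vertices of $Z$, and delete the rest of $Z$. Identify $Y$ with $2h$ fresh colours of $R$ in the same
class. Each vertex of $X$ still has between $1$ and $100$ neighbours, and we apply Lemma \ref{selector} to
its neighbourhood. This uses at most $\kappa h$ stars. With the colours of the sets $Y$ added as own colours,
we obtain a gadget which absorbs every $F'$ as in the statement: the perfect matchings of Theorem \ref{template}
prescribe the colour to be absorbed for each vertex of $X$. Each unused star is mounted as in Lemma \ref{selector}
with $k=1$, for a fresh colour of $R$ which it will always carry.

The set of colours of $R$ which appear on edges inside the stars does not depend on $F'$, and its size is the number
of these edges minus $sh$. So exactly $\lfloor qn\rfloor$ colours of $R$ remain, including the rim colours of
nonadjacent pairs. Assign them bijectively to the spare edges. For an edge with assigned colour $[c]$, choose
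fresh labels $x,x+c\in L'$. Lemma \ref{random} gives at least $\varepsilon^2n/10$ candidates, of which
$O(qn)$ are ruled out.

Two close vertices of $P$ belong to the same star or to the same spare edge. Hence each colour occurs on at most two
close pairs of labelled vertices, once as a rim colour and once on a spare edge.
\end{proof}

\subsection*{The layers}

The centres stay unlabelled until the end. They have no neighbours outside $P$. We write $f$ for the partial
labelling, and while labelling the layers we maintain the following property.
\begin{equation}\label{M}
\mbox{Each element of $\Z_n$ is the difference of $O(\sqrt n)$ close pairs of labelled vertices.}
\end{equation}

\begin{lem}\label{layer}
Suppose that $V_1,\dots,V_{i-1}$ have been labelled and \eqref{M} holds. Then $V_i$ can be labelled with distinct
fresh labels from $L_i\cup L''$, preserving \eqref{M}, so that the edges joining $V_i$ to earlier vertices get distinct
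fresh colours from $C_i\cup F$. Only $o(n)$ labels of $L''$ and $o(n)$ colours of $F$ are used.
\end{lem}
\begin{proof}
Write $V,L,C,k$ for $V_i,L_i,C_i,d_i$, and let $N(v)$ be the set of the $k$ labelled neighbours of $v\in V$.
These sets are pairwise disjoint. We first label all but $o(n)$ vertices of $V$ using only $L$ and $C$.
For this we may assume that $|V|/n$ has a positive limit. Put
$$\lambda=\frac{|V|}{n},\qquad \gamma=\frac{2k|V|}{n},\qquad D=n\lambda\gamma^k,$$
with $\gamma^0=1$. Thus $\lambda=\mu(L)$, $\gamma=\mu(C)$, and $D/n$ has a positive limit.

Split $V$ into $O(\sqrt n)$ groups of size at most $\sqrt n$. We define a hypergraph whose vertices are the members of
$V$, $L$ and $C$, together with {\it auxiliary} vertices $(G,z)$, where $G$ is a group and $z\in\Z_n$.
There is one edge for each $v\in V$ and $x\in L$ such that the colours $[x-f(u)]$, $u\in N(v)$, are distinct
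members of $C$. It consists of $v$, $x$, these $k$ colours, and the vertices $(G,\pm(x-f(w)))$, where $G$ is the group
of $v$ and $w$ runs over the labelled vertices close to $v$. Edges have size $O(1)$.

By Lemma \ref{random}, every $v\in V$ has degree $D+o(n)$. Every auxiliary vertex has degree $O(\sqrt n)$.
An edge containing two given colours $[c],[c']$ arises from a close pair $u,u'$ with $f(u)-f(u')=\pm c\pm c'$,
so by \eqref{M} there are $O(\sqrt n)$ such edges. Any other pair of non-auxiliary vertices is in $O(1)$ edges.
Hence all codegrees are $O(\sqrt n)$.

To bound the remaining degrees we use the following consequence of Chebyshev's inequality. Let
$g_1,\dots,g_M$ be functions $\Z_n\to\{0,1\}$, with $M=O(n)$. Suppose that each has mean $\nu+o(1)$, and that
$g_ag_b$ has mean $\nu^2+o(1)$ for all but $o(n^2)$ pairs $a,b$. Then $\sum_ag_a=\nu M+o(n)$ at all but $o(n)$ points.

For $v\in V$ let $g_v(x)$ indicate that $x-f(u)\in C$ for all $u\in N(v)$. As the sets $N(v)$ are disjoint,
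Lemma \ref{random} gives the hypotheses with $\nu=\gamma^k$. So all but $o(n)$ labels have degree at most
$|V|\gamma^k+o(n)=D+o(n)$.

Suppose that $k\ge1$. For $v\in V$ and $u\in N(v)$ let $g_{v,u}(c)$ indicate that
$$c+f(u)\in L\quad\mbox{and}\quad c+f(u)-f(u')\in C\ \mbox{ for all }u'\in N(v)\setminus\{u\}.$$
By \eqref{M}, each $g_{v,u}$ shares one of the constants $f(u)-f(u')$ with only $O(\sqrt n)$ other such functions.
So Lemma \ref{random} gives the hypotheses with $\nu=\lambda\gamma^{k-1}$. The degree of $[c]$ is at most
$\sum_{v,u}(g_{v,u}(c)+g_{v,u}(-c))$. For all but $o(n)$ colours this is
$2k|V|\lambda\gamma^{k-1}+o(n)=D+o(n)$.

Delete the edges through the $o(n)$ exceptional labels and colours. All degrees are $O(n)$, so $|V|D-o(n^2)$
edges remain, and the maximum degree is now at most $D+o(n)$. By Theorem \ref{nibble} there is a matching of
size $|V|-o(n)$. We label $v$ by $x$ for each of its edges. The labels and colours used are distinct.
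Because of the auxiliary vertices, each difference gains $O(1)$ close pairs from each group, so \eqref{M} persists.

Label the remaining $o(n)$ vertices $v\in V$ one at a time. Choose a fresh $x\in L''$ for which the $[x-f(u)]$,
$u\in N(v)$, are distinct fresh colours of $F$. Lemma \ref{random} gives at least $\varepsilon p^\Delta n/4$
candidates, and only $o(n)$ are ruled out by earlier choices. We also avoid creating a close pair whose difference has
already occurred $\sqrt n$ times. There are $O(n)$ close pairs in all, so this excludes $O(\sqrt n)$ values of $x$,
and \eqref{M} is preserved.
\end{proof}

\subsection*{The closing edges}

\begin{proof}[Proof of Theorem \ref{existence}]
Apply Lemma \ref{absorber}, and then Lemma \ref{layer} to each layer. Since $|C_i|=d_i|V_i|$, the set $U$ of
unused colours in $C_1\cup\dots\cup C_r$ has size $o(n)$. It remains to label $Q$ and the centres.
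The neighbours of $Q$ outside $Q$ are all labelled, and the only edges inside $Q$ are the closing edges.

In labelling $Q$ we use $O(\tau n)$ labels of $L''$ and colours of $F$. The counts given by Lemma \ref{random}
below are at least $\varepsilon^2p^{2\Delta}n/20$. As $\tau$ is small, freshness can always be required.

Take the colours $[c]\in U$ in turn. Choose an unlabelled closing edge $uv$ such that $f(w')-f(w)\ne c$ for all
labelled neighbours $w$ of $u$ and $w'$ of $v$. Such vertices $w,w'$ are equal or close, so by \eqref{M} only
$O(\sqrt n)$ closing edges are excluded. The polynomials $x-f(w)$ and $x+c-f(w')$ are then distinct.
Choose $x$ so that their values give distinct fresh colours of $F$ and so that $x,x+c$ are fresh labels in $L''$.
Put $f(u)=x$ and $f(v)=x+c$. In this way all of $U$ is used, at the cost of $o(n)$ closing edges.

Let $Q'$ be the unlabelled part of $Q$, and let $e'=e_Q-o(n)$ be the number of edges meeting $Q'$. Counting
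edges shows that exactly $sh+e'$ colours of $F$ are unused. We shall label the vertices of $Q'$ one at a time with fresh
labels from $L''$, so that all $e'$ edges get distinct fresh colours of $F$. By Lemma \ref{random} this can be done
with the class of each label prescribed in advance. We must prescribe the classes so that exactly $h$ colours of
$F$ are left in each class. For odd $n$ this is automatic.

Let $n$ be even, and let $h+b$ be the number of unused odd colours of $F$. Then $b=e'/2+o(n)$, and we need
exactly $b$ of the $e'$ edges to be odd. The {\it type} of an unlabelled closing edge $uv$ records how many labelled
neighbours of each parity $u$ and $v$ have. There are $O(1)$ types, so all but $O(1)$ of these edges can be
arranged in $J\ge\tau n/3$ pairs of equal type. Give arbitrary parities to the ends of the unpaired edges and to $w_0$.

Consider a pair in which each closing edge meets $g$ edges of $H$, itself included. If the ends of its two closing edges get
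the parities $(0,0)$ and $(1,1)$, then exactly $g-1$ of these $2g$ edges are odd. If they get $(0,1)$ and $(1,0)$,
then exactly $g+1$ are odd. Thus we can make the number of odd edges meeting $Q'$ equal to any of
$$b_0-J,\quad b_0-J+2,\quad\dots,\quad b_0+J,\qquad\mbox{where } b_0=e'/2+O(1).$$
Since $b=b_0+o(n)$, it suffices to show that these numbers can be given the parity of $b$.

If $w_0$ is defined, changing its parity changes $b_0$ by an odd number, and we are done. Otherwise all
degrees of $H$ are even, and the number $\sigma$ of odd colours in $S$ is even. Choose any of the above assignments
of parities, say with $b'$ odd edges meeting $Q'$. Place the centres temporarily as in Lemma \ref{absorber}, for an
arbitrary admissible $F'$. The number of odd edges of $H$ is then $\sigma-b+b'$. By Lemma \ref{cut} it is even,
so $b'\equiv b\pmod2$.

Hence $Q'$ can be labelled so that the set $F'$ of unused colours of $F$ has exactly $h$ colours in each class.
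The edges not inside $P$ now carry each colour of $S\setminus(R\cup F')$ once. Place the centres according to
Lemma \ref{absorber}. Their labels were reserved, so $f$ is injective, and it is an $S$-labelling.
This contradicts the choice of our sequence.
\end{proof}

\section{Conclusion}

We can now deduce Theorem \ref{main}. A graph whose components all have at least three vertices has at most $3m/2$
vertices. So, for large $m$, Theorem \ref{existence} applies with $\varepsilon=1/5$ and with $S$ the set of all colours.
We use it for $H$ and $n=2m+1$ in case $(i)$, and for $H$ and $n=2m+2$ in case $(ii)$, where the number of odd colours is
$\lceil m/2\rceil$. In case $(iii)$ we use it for $H$ minus a vertex of degree $1$ and $n=2m-1$.
Lemma \ref{DF} gives the decompositions, and Theorem \ref{non-existence} gives the converses.

For the graphs of Theorem \ref{main}, the table shows when the translates of a single copy of $H$ form a decomposition.

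\begin{center}
\begin{tabular}{|l|c|c|l|}
\hline Graph & Group & Fixed vertices & Existence\\
\hline $K_{2m+1}$ & $\Z_{2m+1}$ & $0$ & Always\\
\hline $K_{2m+2}-I$ & $\Z_{2m+2}$ & $0$ & Iff some degree is odd or $m\equiv0,3\pmod4$\\
\hline $K_{2m}$ & $\Z_{2m-1}$ & $1$ & Iff some degree is $1$\\
\hline
\end{tabular}
\end{center}

In particular, for each $k\ge2$ all but finitely many $k$-regular graphs have a $\rho$-labelling. The proof gives no
explicit value of $m_0$, so finitely many cases of the conjecture on $2$-regular graphs are left undecided. Theorem
\ref{existence} also allows isolated edges, provided that they form at most a fixed proportion, less than $1$, of all edges.
The conjecture on bipartite graphs is not settled here when the degrees are unbounded or when almost all edges are isolated.

\end{document}
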